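\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
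\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Prod}{{\prod}_{\cF}}
\newcommand{\Prodb}{{\prod}_{\cF}^{\flat}}

\begin{document}
\title{An Ax--Kochen theorem for $K(n)$-local spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chromatic homotopy theory at a fixed height is known to become algebraic as the prime grows, but the algebraic categories involved still depend on the prime through the Morava stabilizer group. We remove this dependence for $K(n)$-local spectra of bounded length. Their ultraproduct is equivalent to an explicit category of characteristic zero, built from the Iwahori Lie algebra of $\mathfrak{gl}_n(k[[\varpi]])$ acting near a point of projective space. It is also equivalent to the ultraproduct of function field analogues. We deduce a transfer principle, show that the homotopy groups of such spectra are eventually independent of the prime at every height, and prove that the homotopy of the $K(n)$-local Smith--Toda complex has size $\exp(\Theta(n^2))$.
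\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{\bf Motivation and background}
The computations of chromatic homotopy theory look the same at all large primes. The homotopy of the $K(2)$-local sphere, for instance, is described by one set of formulas for all $p\geq 5$ \cite{SY,Beh}. One would like to explain this uniformity at every height, without first carrying out the computations.

Barthel, Schlank, and Stapleton \cite{BSS} took the first step. Guided by the isomorphism
\[
\Prod \Q_p \cong \Prod \F_p(\!(\varpi)\!)
\]
of Ax and Kochen \cite{AK}, they proved that the $E(n)$-local categories $\Sp_{n,p}$ and Franke's algebraic categories have equivalent ultraproducts. The $K(n)$-local version is in \cite{BSS2}, and versions at individual primes are due to Pstr\k{a}gowski \cite{Pst}, Patchkoria--Pstr\k{a}gowski \cite{PP}, Barkan \cite{Bar}, and Aamb\o{} \cite{Aam}.

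These theorems compare topology with algebra at one and the same prime. They do not compare different primes, since the algebra in question is that of formal groups in characteristic $p$. In the theorem of Ax and Kochen, by contrast, both sides are governed by a field $k(\!(\varpi)\!)$ of residue characteristic zero, in which $p$ has turned into a variable. We prove a theorem of this second kind. It concerns compact $K(n)$-local spectra, filtered by the length of their Morava $E$-homology.

\begin{thm*}
For every $n\ge 1$, the ultraproduct of the categories of $K(n)$-local spectra of bounded length is equivalent to the ultraproduct of their function field analogues. Both are equivalent to a periodic derived category of Lie algebra representations over $k[[\varpi]]$, where $k$ has characteristic zero.
\end{thm*}

\paragraph{\bf In more detail}
Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$. Let $e_0,\dots,e_{n-1}$ be coordinates on $\mathbb{P}^{n-1}_R$ and put $e_{i+n}=\varpi e_i$. The operators
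\[
e_{a+j}\,\frac{\partial}{\partial e_a},\qquad 0\le a<n,\quad 1\le j\le n,
\]
span a Lie algebra $\fr$, the radical of an Iwahori subalgebra of $\mathfrak{gl}_n(R)$. It fixes the point $[1:0:\dots:0]$ of the special fiber. We write $\cH(R,X)$ for the category of finite length sheaves at this point with a nilpotent action of $\fr$ and a grading by an abelian group $X$; see Definition~\ref{def:H}.

Fix a non-principal ultrafilter $\cF$ on the primes, and put $k=\Prod\F_p$ and $X_\cF=\Prod\Z/(p^n-1)$. The symbol $\Prodb$ denotes the part of an ultraproduct consisting of objects of bounded length, $\Per$ is Franke's periodic derived category, and $\Theta$ is the functor $(-\otimes\cO(1))[-2]$. The precise form of the theorem above is the following.

\begin{thm*}[Theorem~\ref{thm:main}]
There are equivalences of stable $\infty$-categories
\[
\Prodb\Sp_{n,p}\;\simeq\;\cD^b\big(\cH(k[[\varpi]],X_\cF)\big)/\Theta\;\simeq\;\Prodb\Per\big(\Ind\cH(\F_p[[\varpi]],\Z/(p^n-1))\big).
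\]
The composite preserves length, and multiplication by $p$ on the left corresponds to multiplication by $\varpi$.
\end{thm*}

No formal group, Frobenius map, or profinite group appears in the middle term. The primes enter only through the field $k$ and the grading group $X_\cF$.\\

\paragraph{\bf Applications}
An $\infty$-categorical transfer principle is asked for in \cite{BSS}. For spectra of bounded length, our theorem gives one at the level of triangulated categories, between mixed and equal characteristic (Corollary~\ref{cor:transfer}). It also shows that the automorphism group of the formal disc acts on $\Prodb\Sp_{n,p}$.

The comparison of homotopy groups is effective. Let $I$ be the maximal ideal of the Lubin--Tate ring, and let $S/I^\ell$ be the $K(n)$-local spectrum with Morava module $E_*/I^\ell$.

\begin{thm*}[Theorems~\ref{thm:effective} and~\ref{thm:constant}]
If $p\ge 2n\ell+n(n+1)^2/2$, every homotopy group of $S/I^\ell$ is a cohomology group of an explicit complex with at most $2^{n^2}$ cyclic summands. For every $f\in\Z[x]$ and $j\in\Z$, there are positive integers $a_1,\dots,a_r$ such that
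\[
\pi_{2f(p)+j}(S/I^\ell)\cong \Z/p^{a_1}\oplus\dots\oplus\Z/p^{a_r}
\]
for all sufficiently large $p$.
\end{thm*}

The second statement holds for every spectrum defined by Lie-theoretic data over $\Z[\varpi]$.

The Lie-theoretic side has a grading by powers of $\varpi$. It turns an Euler characteristic into a strong lower bound. Let $d(n,p)$ be the dimension of the homotopy of the local Smith--Toda complex $S/I$ over one period. At large primes its first values are $2$, $12$, $152$, and $3440$, by work of Ravenel \cite{Rav} and Salch \cite{Sal4}.

\begin{thm*}[Theorem~\ref{thm:size}]
Let $c=\frac{1}{2\pi}\sum_{m\ge1}\sin(m\pi/3)/m^2=0.1615\ldots$. Uniformly in $p\ge 2n+n(n+1)^2/2$,
\[
\exp\big(cn^2-O(n\log n)\big)\le d(n,p)\le 2^{n^2}.
\]
\end{thm*}

We fall short of the $K(n)$-local sphere itself. Its homotopy groups are now known to be finitely generated \cite{OAI}, but we do not prove that they are independent of $p$. The limits in $\ell$ and in $p$ cannot simply be exchanged: for $n\ge2$, the class $v_1^p$ lies in $I^p$ and is invisible at every fixed length. We also make no claim about monoidal structures.\\

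\paragraph{\bf Outline of the results and proof}
The passage from spectra to comodules is the theorem of \cite{BSS}, which we use in the form given in \cite{PP}. What remains has two parts.

Section~\ref{sec:lin} linearizes the action of the stabilizer group below order $p$. In that range the Lubin--Tate space is a neighborhood of a point in projective space. This is the infinitesimal part of the period map of Gross--Hopkins \cite{GH} and Devinatz--Hopkins \cite{DH}. In the same range the Iwasawa algebra is an enveloping algebra, by the methods of Lazard \cite{Laz}. Galois descent then produces the split Iwahori Lie algebra over $\Z_p$.

Section~\ref{sec:der} compares derived categories. An equivalence between modules of bounded length does not by itself identify higher $\Ext$ groups, because a class might only be represented by extensions whose length grows with $p$. We exclude this with bounds that are uniform in $p$.

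The use of Lie algebras in this subject goes back to Morava and Ravenel, and $\fr/\varpi\fr$ is Ravenel's Lie algebra $L(n,n)$ \cite{Rav}. For trivial coefficients, its cohomology was identified with that of the stabilizer group at large primes by Salch \cite{Sal}, and the part of weight zero was computed by Kang and Salch \cite{KS}. These are the closest earlier results on independence of $p$ known to us. The idea of using ultraproducts to complete the analogy with Ax--Kochen belongs to the program of \cite{BSS}. Bounding nilpotent Lie algebra cohomology by a multigraded Euler characteristic is an idea of Deninger and Singhof \cite{DS}.\\

\paragraph{\bf Conventions}
\begin{itemize}
\item The height $n\ge1$ is fixed, $p>n+1$, $q=p^n$, and $W=W(\F_q)$. We put
\[
\delta=n(n+1)^2/2.
\]
\item A quantity is \emph{uniformly bounded} if it has a bound independent of $p$.
\item A filtered free module is a finite sum of copies of a filtered ring, with generators in given degrees. A filtered complex is \emph{strictly exact} if its associated graded is exact.
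\item The Matlis dual over a complete discrete valuation ring is written $(-)^\vee$. For compact modules we take continuous duals.
\end{itemize}

\section{Recollections}

\subsection{Ultraproducts}
The ultraproduct of $\infty$-categories $\cC_p$ is $\Prod\cC_p=\colim_{U\in\cF}\prod_{p\in U}\cC_p$. Its mapping spaces are the ultraproducts of the mapping spaces, and it is stable if the $\cC_p$ are \cite[Section 3]{BSS}. Suppose that objects of $\cC_p$ have a length, and let $\cC_p^{\le\ell}$ be the full subcategory of objects of length at most $\ell$. We set
\[
\Prodb\cC_p=\colim_\ell\Prod\cC_p^{\le\ell}.
\]

We also need orbit categories. Let $\cD$ be a small idempotent complete stable $\infty$-category with an autoequivalence $\Theta$. Then $\cD/\Theta$ is the colimit of the resulting $\Z$-action among such $\infty$-categories. Its ind-completion consists of ind-objects $Y$ with an equivalence $Y\simeq\Theta Y$. Hence the image of $\cD$ generates $\cD/\Theta$ as a thick subcategory, and the mapping spectrum between the images of $M$ and $N$ is $\bigoplus_{m\in\Z}\Hom(M,\Theta^mN)$.

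\subsection{Morava modules}
Let $\Gamma$ be the Honda formal group of height $n$ over $\F_q$. Its endomorphism ring $\cO_n$ is generated over $W$ by an element $S$ with $S^n=p$ and $Sa=\sigma(a)S$. Put $\fj=S\cO_n$. The extended stabilizer group is
\[
G=P\rtimes\Delta,\qquad P=1+\fj,\qquad \Delta=\mu_{q-1}\rtimes\Gal(\F_q/\F_p).
\]
The order of $\Delta$ is prime to $p$. Let $E$ be the associated Morava $E$-theory, $I\subset E_0$ the maximal ideal, and $\omega=\pi_2E$.

Let $\cG_p$ be the category of $E_0E$-comodules, with the twist $N(1)=N\otimes\omega^{-1}$. It is equivalent to the category of evenly graded $E(n)_*E(n)$-comodules \cite{HS05}. We use three standard facts.
\begin{enumerate}
\item[(F1)] Every object of $\cG_p$ has injective dimension at most $n^2+n$ \cite[Section 2]{Pst}.
\item[(F2)] The category $\cG_p$ is a product of blocks indexed by $\Z/(p-1)$, and the twist moves each block to the next. This is because $E(n)_*E(n)$ is concentrated in degrees divisible by $2(p-1)$.
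\item[(F3)] The $I$-power torsion comodules are the discrete $E_0$-modules with a semilinear action of $G$. Their $\Ext$ groups in $\cG_p$ may be computed in this subcategory, and $\Ext^s(E_0,N)=H^s(G;N)$.
\end{enumerate}
Fact (F3) is Morava's change of rings theorem. It follows from the isomorphism $E_0E/I^a\cong C(G,E_0/I^a)$ \cite{Hov}, which shows that coinduction from an injective torsion $E_0$-module gives an injective comodule.

Let $\cA_p\subset\cG_p$ consist of the comodules of finite length over $E_0$. A simple object is killed by $I$ and fixed by $P$. The Galois group preserves the eigenspaces of $\mu_{q-1}$, so the simple objects are the $\omega^t/I$, and all have length one over $E_0$.

The \emph{length} of $Y\in\Sp_{n,p}$ is the length of $E_0Y\oplus E_1Y$ over $E_0$. The objects of finite length are the compact $K(n)$-local spectra \cite[Section 8]{HS99}.

\subsection{Franke's category}
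Let $\cG$ be a Grothendieck category with a twist. We write $\Per(\cG)$ for the $\infty$-category of complexes $Y$ equipped with an isomorphism $Y[2]\cong Y(1)$, with quasi-isomorphisms inverted. The length of $Y$ is that of $H_0Y\oplus H_1Y$. The forgetful functor to $\cD(\cG)$ has a left adjoint $\Pi$, and the complex underlying $\Pi M$ is $\bigoplus_m M(m)[-2m]$. There is a natural equivalence $\Pi\Theta\simeq\Pi$, where $\Theta M=M(1)[-2]$.

\begin{thm}[{\cite[Theorems 7.56 and 8.13]{PP}}]\label{thm:PP}
If $m=2p-2-n^2-n$ is positive, the homotopy $m$-categories of $\Sp_{n,p}$ and $\Per(\cG_p)$ are equivalent. Under this equivalence, $E$-homology corresponds to homology.
\end{thm}

Since $m\to\infty$, passing to homotopy $m$-categories does not change the ultraproduct. We obtain an equivalence which preserves length:
\begin{equation}\label{eq:alg}
\Prodb\Sp_{n,p}\simeq\Prodb\Per(\cG_p).
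\end{equation}

\subsection{Lazard's filtration}\label{ssec:lazard}
Let $v$ be the valuation on $\cO_n$ with $v(S)=1$. Since $p>n+1$, the function $g\mapsto v(g-1)/n$ is a $p$-valuation on $P$. An ordered basis $g_1,\dots,g_{n^2}$ has $n$ elements with $v(g_i-1)=j$ for each $1\le j\le n$.

The Iwasawa algebra $\Lambda=\Z_p[[P]]$ has the topological basis of ordered monomials in the $g_i-1$. Filter it by giving $p$ degree $n$ and $g_i-1$ degree $v(g_i-1)$. Lazard's theorem says that this is a complete ring filtration, independent of the basis, with
\[
\gr\Lambda\cong U_{\F_p[\varpi]}(\gr\fj),
\]
where $\varpi$ is the class of $p$ \cite[Chapter III]{Laz}, \cite[Section 28]{Sch}. Every generator has degree at most $n$, so $\Fil^{n\ell}\Lambda\subset(\Fil^1\Lambda)^\ell$.

We also use the following lifting principle \cite[Chapter V]{Laz}. Over a complete filtered ring, a resolution of $\gr N$ by finitely generated graded free modules lifts to a strictly exact filtered free resolution of the complete filtered module $N$, with generators in the same degrees.

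\section{Linearization}\label{sec:lin}

In this section we define the Lie-theoretic categories and identify them with Morava modules in a range that grows linearly with $p$.

\subsection{The Lie-theoretic model}
Let $R$ be $\Z[\varpi]$ or a complete discrete valuation ring with uniformizer $\varpi$. Let $M_R$ be free on $e_0,\dots,e_{n-1}$, and put $e_{i+n}=\varpi e_i$. For $0\le a<n$ and $1\le j\le n$, let $x_{a,j}\in\End(M_R)$ send $e_a$ to $e_{a+j}$ and the other basis vectors to zero. These form a basis of a Lie subalgebra $\fr=\fr_R$. It consists of the endomorphisms that carry the span of $\{e_i\}_{i\ge m}$ into the span of $\{e_i\}_{i>m}$ for every $m\geq0$.

Put $w_i=e_i/e_0$ and
\[
A=R[w_1,\dots,w_{n-1}],\qquad \fm=(\varpi,w_1,\dots,w_{n-1}),\qquad \cO(t)=A\cdot e_0^t .
\]
The element $x_{a,j}$ acts on these by $e_{a+j}\,\partial/\partial e_a$. Let $B=A\rtimes U_R(\fr)$, and let $J\subset B$ be the ideal generated by $\fm$ and $\fr$. Since $\fr$ maps $A$ into $\fm$, we have $B/J=R/\varpi$.

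Two gradings are present. The \emph{weight} lies in $\Z^n$: the vector $e_i$ has weight $\varepsilon_i$, with indices read modulo $n$, and $R$ has weight zero. The \emph{degree} is given by
\[
\deg\varpi=n,\qquad \deg w_i=i,\qquad \deg x_{a,j}=j.
\]
It is a grading when $R=\Z[\varpi]$. In general it defines filtrations of $A$, $U_R(\fr)$, and $B$, whose associated graded rings are the corresponding rings over $(R/\varpi)[\varpi]$.

\begin{defn}\label{def:H}
Let $R$ be a complete discrete valuation ring, and let $X$ be an abelian group with a homomorphism $\Z^n\to X$. Then $\cH(R,X)$ is the category of $X$-graded $B$-modules which have finite length over $R$ and are killed by a power of $J$. Its twist is $N(t)=N\otimes_A\cO(t)$.
\end{defn}

The simple objects have length one over $R$ and are indexed by $X$. We write $H^s(\fr;N)_0$ for the weight zero part of the cohomology of the Chevalley--Eilenberg complex $\Hom_R(\bigwedge^s\fr,N)$. For $X=\Z/(q-1)$ we always take $\varepsilon_i=p^{-i}$, and for $R=\Z_p$ or $W$ we take $\varpi=p$.

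\subsection{The Lubin--Tate ring below order $p$}
Let $M$ be the value on $W$ of the covariant Dieudonn\'e crystal of $\Gamma$. It is free of rank $n$ over $W$, the group $G$ acts semilinearly, and $M/SM$ is the Lie algebra of $\Gamma$. Choose a Galois-invariant lift $e_0$ of a generator of $M/SM$ on which $\zeta\in\mu_{q-1}$ acts by $\zeta$. The vectors $e_i=S^ie_0$ identify $M$ with $M_W$. They are Galois-invariant, and $\zeta$ acts on $e_i$ by $\zeta^{p^{-i}}$.

For $b\in W$, the element $bS^j$ sends $e_i$ to $\sigma^{-i-j}(b)e_{i+j}$. Since $W\otimes_{\Z_p}W\cong W^n$, it follows that
\begin{equation}\label{eq:split}
W\otimes_{\Z_p}\fj\cong\fr_W .
\end{equation}
This isomorphism respects the filtrations and the action of $\Delta$. The Galois invariants of the right hand side are $\fr_{\Z_p}$.

The action of $G$ on $M$ gives an action on $\cO(t)/\fm^\ell$, formed over $W$.

\begin{lem}\label{lem:period}
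For $\ell\le p-1$, there are compatible $G$-equivariant isomorphisms $E_0/I^\ell\cong A/\fm^\ell$ and $\omega^{-t}/I^\ell\cong\cO(t)/\fm^\ell$. These modules are killed by $\Fil^{n\ell}\Lambda$.
\end{lem}
\begin{proof}
Let $C$ be an Artinian local $W$-algebra with residue field $\F_q$ and $\fm_C^{p-1}=0$. Put $\gamma_i(x)=x^i/i!$ for $i<p$, and $\gamma_i=0$ for $i\ge p$. This is a functorial nilpotent divided power structure on $\fm_C$. It is compatible with the one on $pW$, because $p^i/i!\in p^{p-1}W$ for $i\ge p$.

By Grothendieck--Messing theory \cite[Chapter V]{Mes}, deformations of $\Gamma$ to $C$ correspond to rank one quotients of $M\otimes_WC$ lifting $M/SM$. The quotient is the Lie algebra of the deformation. On such rings $C$, the two functors are represented by $E_0/I^{p-1}$ and $A/\fm^{p-1}$. The correspondence is natural in $(\Gamma,\F_q)$, hence $G$-equivariant, and it identifies $\omega^{-1}$ with $\cO(1)$.

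If $v(g-1)=j$, then $ge_i-e_i$ lies in the span of $\{e_m\}_{m\ge i+j}$. So $g-1$ raises the degree filtration of $\cO(t)$ by at least $j$. Multiplication by $p$ raises it by $n$. All degrees in $\cO(t)/\fm^\ell$ are at most $n(\ell-1)$, which gives the last claim.
\end{proof}

\subsection{The Iwasawa algebra below order $p$}
Filter $U=U_{\Z_p}(\fj)$ by giving $p$ degree $n$ and $x\in\fj$ degree $v(x)$. In a non-unital $\Z_{(p)}$-algebra whose $p$th power vanishes, the truncated exponential and logarithm are defined. They satisfy the Baker--Campbell--Hausdorff formula, since its terms of length less than $p$ have $p$-integral coefficients.

\begin{prop}\label{prop:iwasawa}
The rule $g\mapsto\exp(\log g)$ gives a $\Delta$-equivariant isomorphism of filtered rings
\[
\Lambda/\Fil^p\cong U/\Fil^p .
\]
\end{prop}
\begin{proof}
Take $\log g$ in $\fj/\fj^p$ and its exponential in $U/\Fil^p$. The map $\fj/\fj^p\to\Fil^1U/\Fil^pU$ is a Lie homomorphism. By the Baker--Campbell--Hausdorff formula, our rule is a group homomorphism, so it extends to $\Lambda$. It sends $g_i-1$ to the element $g_i-1\in\fj\subset U$, up to terms of higher degree. It is therefore filtered. In degrees below $p$, it matches the two Poincar\'e--Birkhoff--Witt bases of $U_{\F_p[\varpi]}(\gr\fj)$.
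\end{proof}

Thus $P$-modules and $\fj$-modules are the same thing once they are killed by $\Fil^p$.

\begin{lem}\label{lem:tensor}
Let $N$ and $N'$ be killed by $\Fil^r\Lambda$ and $\Fil^{r'}\Lambda$, where $r+r'\le p$. Then $N\otimes N'$ is killed by $\Fil^p\Lambda$, and $x\in\fj$ acts on it by $x\otimes1+1\otimes x$.
\end{lem}
\begin{proof}
Filter $N$ by the submodules $\Fil^i\Lambda\cdot N$, and likewise $N'$. The operator $g\otimes g-1$ raises the tensor product filtration by at least $v(g-1)$, and $p$ raises it by $n$. This proves the first claim. The second is the identity $\log(g\otimes g)=\log g\otimes1+1\otimes\log g$, applied to commuting unipotent operators in a nilpotent algebra of index at most $p$.
\end{proof}

\begin{prop}\label{prop:vanest}
If $N$ is a finite module killed by $\Fil^{p-\delta}\Lambda$, there is a natural isomorphism $H^*(P;N)\cong H^*(\fj;N)$. It is equivariant for any compatible action of $\Delta$.
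\end{prop}
\begin{proof}
The Chevalley--Eilenberg resolution of $\F_p[\varpi]$ over $\gr\Lambda$ has generators in degrees at most $n^2(n+1)/2\le\delta$. Lift it to a strictly exact filtered free resolution $F_\bullet$ of $\Z_p$ over $\Lambda$. Let $F'_\bullet$ be the Chevalley--Eilenberg resolution of $\Z_p$ over $U$. It is strictly exact, with generators in the same degrees.

By Proposition~\ref{prop:iwasawa}, $F_\bullet/\Fil^p$ and $F'_\bullet/\Fil^p$ are strictly exact resolutions of $\Z_p/\Fil^p$ over the same filtered ring. Their terms are projective, relative to strict surjections, among filtered modules with $\Fil^p=0$. So the two complexes are homotopy equivalent, by a map that is unique up to homotopy.

The generators have degree at most $\delta$, so any homomorphism from $F_s$ or $F'_s$ to $N$ kills $\Fil^p$. Applying $\Hom(-,N)$ gives the isomorphism. Uniqueness up to homotopy shows that it does not depend on $F_\bullet$, which implies equivariance.
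\end{proof}

\subsection{Morava modules of small level}
We say that $N\in\cA_p$ has \emph{level} $\ell$ if it is killed by $I^\ell$ and $\Fil^{n\ell}\Lambda$. An object of $\cH(\Z_p,\Z/(q-1))$ has level $\ell$ if it is killed by $\fm^\ell$ and $\Fil^{n\ell}U_{\Z_p}(\fr)$. On both sides, an object of length at most $\ell$ has level $\ell$.

\begin{thm}\label{thm:abelian}
Suppose that $p>2n\ell$. There is an exact equivalence $N\mapsto N^{\mathrm{Lie}}$ between the objects of level $\ell$ in $\cA_p$ and in $\cH(\Z_p,\Z/(q-1))$, with the following properties.
\begin{enumerate}
\item It preserves length and is independent of $\ell$.
\item It sends $\omega^{-t}/I^\ell$ to $\cO(t)/\fm^\ell$. If $N$ and $N(t)$ have level $\ell$, it sends $N(t)$ to $N^{\mathrm{Lie}}(t)$.
\item If $p\ge n\ell+\delta$, then $H^s(G;N)\cong H^s(\fr;N^{\mathrm{Lie}})_0$.
\end{enumerate}
\end{thm}
\begin{proof}
We first find the action of $\fj$ on the modules of Lemma~\ref{lem:period}. On $M/p^\ell$ it is the tautological action. By Lemma~\ref{lem:tensor}, it satisfies the Leibniz rule for the products of the modules $\cO(t)/\fm^\ell$. The equivariant map $M/p^\ell\to\cO(1)/\fm^\ell$ then gives
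\[
x(e_i)=x(w_i)\,e_0+w_i\,x(e_0).
\]
This determines the action on $w_i$, and hence on all the $\cO(t)/\fm^\ell$. Under \eqref{eq:split}, it is the action by the operators $e_{a+j}\,\partial/\partial e_a$.

Now let $N$ have level $\ell$. By Lemma~\ref{lem:period}, it is a module over $A/\fm^\ell$. By Proposition~\ref{prop:iwasawa} and \eqref{eq:split}, its $W$-linear action of $P$ is the same as an action of $\fr_W$. Semilinearity of the $P$-action means that $A/\fm^\ell\otimes N\to N$ is $P$-equivariant. By Lemma~\ref{lem:tensor}, this is equivalent to the Leibniz rule. So $N$ is precisely a $B$-module over $W$ with a compatible action of $\Delta$.

The action of $\mu_{q-1}$ is a grading by $\Z/(q-1)$, which the Galois group preserves. Put $N^{\mathrm{Lie}}=N^{\Gal}$. Galois descent for $W/\Z_p$ shows that this is an equivalence, and (1) is clear. Part (2) follows from the first paragraph, together with Lemma~\ref{lem:tensor} applied to the surjection $N\otimes\cO(t)/\fm^\ell\to N(t)$. For (3), Proposition~\ref{prop:vanest} gives
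\[
H^s(G;N)=H^s(P;N)^\Delta\cong H^s(\fr_W;N)^\Delta=H^s(\fr;N^{\mathrm{Lie}})_0.\qedhere
\]
\end{proof}

\begin{ex}
Let $n=2$ and $w=e_1/e_0$. Then $x_{1,1}(w)=p$ and $x_{0,1}(e_0^t)=t\,w\,e_0^t$. These are the linear forms of the formula for the right unit on $v_1$, and of the first Bockstein on the powers of $v_2$.
\end{ex}

\begin{cor}\label{cor:abelian}
There are equivalences of abelian categories, compatible with the twists,
\[
\Prodb\cA_p\simeq\cH(k[[\varpi]],X_\cF)\simeq\Prodb\cH(\F_p[[\varpi]],\Z/(p^n-1)).
\]
\end{cor}
\begin{proof}
Let $R_p$ be $\Z_p$ or $\F_p[[\varpi]]$, and put $R=\lim_m\Prod R_p/\varpi^m$. In both cases $R$ is a complete discrete valuation ring with residue field $k$ of characteristic zero. By Cohen's structure theorem, it is isomorphic to $k[[\varpi]]$, with the given uniformizer going to $\varpi$.

An object of length at most $\ell$ in $\cH(R_p,\Z/(q-1))$ is described by finitely many data. These are at most $\ell$ weights, a sum of cyclic $R_p/\varpi^\ell$-modules in each weight, and the homogeneous operators $w_i$ and $x_{a,j}$. They satisfy finitely many equations: the relations of $B$, and $J^\ell=0$. Morphisms are also matrices satisfying finitely many equations. By \L o\'s's theorem, $\Prodb\cH(R_p,\Z/(q-1))\simeq\cH(R,X_\cF)$. Now apply Theorem~\ref{thm:abelian}.
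\end{proof}

\section{Derived categories}\label{sec:der}

This section proves the main theorem. We give a criterion under which ultraproducts commute with the formation of periodic derived categories, and then check it on both sides.

\subsection{A criterion}
Let $\cG'_p$ be Grothendieck categories with twists. Let $\cA'_p\subset\cG'_p$ be Serre subcategories of objects of finite length, stable under the twist and its inverse. Objects outside $\cA'_p$ are given infinite length.

\begin{prop}\label{prop:criterion}
Suppose that the following hold for all large $p$.
\begin{enumerate}
\item[(a)] Every object has injective dimension at most $d$, where $d\geq1$ is independent of $p$.
\item[(b)] The category $\cG'_p$ is a product of blocks indexed by $\Z/(p-1)$, and the twist moves each block to the next.
\item[(c)] Every $N\in\cA'_p$ embeds in an object $N'\in\cA'_p$ such that $\Ext^s(L,N)\to\Ext^s(L,N')$ vanishes for all $s>0$ and all simple $L\in\cA'_p$. The length of $N'$ is uniformly bounded in terms of the length of $N$.
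\end{enumerate}
Put $\cA'=\Prodb\cA'_p$. Then $\Pi$ induces an equivalence
\[
\cD^b(\cA')/\Theta\simeq\Prodb\Per(\cG'_p).
\]
An object on the right has length at most $\ell$ if and only if it is an iterated extension of at most $\ell$ shifts of objects $\Pi L$, with $L\in\cA'$ simple.
\end{prop}
\begin{proof}
The functor $\cA'\to\Prod\cD(\cG'_p)$ sends short exact sequences to cofiber sequences. So it extends to an exact functor on $\cD^b(\cA')$, by the universal property of the bounded derived category \cite[Section 7.4]{BCKW}.

For simple $L\in\cA'$, consider the map of $\delta$-functors in $N$
\[
\Ext^s_{\cA'}(L,N)\longrightarrow\Prod\Ext^s_{\cG'_p}(L_p,N_p).
\]
It is an isomorphism for $s=0$. For $s>0$, every class on either side is killed by some monomorphism in $\cA'$. On the left this is a property of Yoneda extensions, and on the right it is (c). By dimension shifting, the map is an isomorphism for all $s$. D\'evissage extends this from $L$ to all objects of $\cA'$.

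Compose with $\Pi$. The result lands in $\Prodb\Per(\cG'_p)$, which is stable and idempotent complete. Since $\Pi\Theta\simeq\Pi$, it factors through $\cD^b(\cA')/\Theta$. For $M,N\in\cA'_p$ we have
\[
\pi_j\Hom(\Pi M,\Pi N)=\bigoplus_m\Ext^{-j-2m}(M,N(m)).
\]
By (a), the sum ranges over a finite set independent of $p$, so it commutes with the ultraproduct. The functor on $\cD^b(\cA')/\Theta$ is therefore fully faithful.

Finally, let $Y\in\Per(\cG'_p)$ be nonzero of length at most $\ell$, where $2p-2>\ell d$. Consider the set $T$ of integers $i$ such that $H_iY$ has a nonzero component in the block with index $0$. By (b), each composition factor of $H_0Y\oplus H_1Y$ contributes one residue class modulo $2p-2$ to $T$. So there is an $i\in T$ with $i+1,\dots,i+d\notin T$.

Choose a simple subobject $L\subset H_iY$ in the block with index $0$. In the spectral sequence
\[
\Ext^s(L,H_jY)\Longrightarrow\pi_{j-s}\Hom(\Pi L,Y),
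\]
which converges by (a), the differentials on this inclusion land in subquotients of $\Ext^r(L,H_{i+r-1}Y)$ for $r\ge2$. These groups vanish, by the choice of $i$ when $r\le d$ and by (a) otherwise. We obtain a map $(\Pi L)[i]\to Y$ that is injective on homology, and its cofiber has smaller length.

By induction, $Y$ is an iterated extension of at most $\ell$ shifts of objects $\Pi L$. Since $(\Pi L)[2]\simeq\Pi(L(1))$, we may take all shifts to be $0$ or $1$. This proves essential surjectivity. It also proves the last assertion, because length is subadditive in cofiber sequences.
\end{proof}

\subsection{Filtered rings}
The next lemma is the source of the uniform bounds.

\begin{lem}\label{lem:filtered}
Let $C$ be either $\Lambda$, or the completion of $B$ over a complete discrete valuation ring. Let $\kappa=C/\Fil^1$ and $Q_j=(C/\Fil^j)^\vee$. On discrete $C$-modules, $\Ext^s(\kappa,-)$ vanishes for $s>n^2+n$. For $s>0$ and $j\geq1$, the map
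\[
\Ext^s(\kappa,Q_j)\to\Ext^s(\kappa,Q_{j+\delta})
\]
is zero. The length of $Q_j$ is bounded in terms of $n$ and $j$.
\end{lem}
\begin{proof}
The Poincar\'e--Birkhoff--Witt filtration of $\gr C$ has a polynomial ring as its associated graded. It has at most $n^2+n$ generators, whose degrees add up to at most
\[
n(n+1)/2+n^2(n+1)/2=\delta .
\]
This bounds the length of $Q_j$. It also shows that $\Tor^{\gr C}(\kappa,\kappa)$ is a subquotient of the exterior algebra on these generators. Lifting a minimal resolution, we obtain a strictly exact filtered free resolution $F_\bullet$ of $\kappa$. It has length at most $n^2+n$ and generators in degrees between $0$ and $\delta$. This proves the vanishing statement.

The group $\Ext^s(\kappa,Q_j)$ is dual to $H_s(F_\bullet/\Fil^jC\cdot F_\bullet)$. We have
\[
\Fil^{j+\delta}C\cdot F_\bullet\subset\Fil^{j+\delta}F_\bullet\subset\Fil^jC\cdot F_\bullet .
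\]
So the dual of our map factors through $H_s(F_\bullet/\Fil^{j+\delta}F_\bullet)$. This group is zero for $s>0$, by strict exactness.
\end{proof}

For $B$, all of these constructions can be made homogeneous for the weight. The lemma therefore holds for $X$-graded modules too.

\begin{cor}\label{cor:ff}
The categories $\Ind\cH(\F_p[[\varpi]],\Z/(q-1))$ satisfy the hypotheses of Proposition~\ref{prop:criterion}.
\end{cor}
\begin{proof}
In a locally finite category, injective dimension is detected by simple objects. So (a) follows from Lemma~\ref{lem:filtered}. For (b), reduce weights modulo $p-1$. Each $\varepsilon_i$ maps to $1$, so $B$ lies in weight $0$ and $\cO(1)$ in weight $1$.

For (c), let $N$ have length at most $\ell$. It is killed by $\Fil^{n\ell}B$, and its dual has at most $\ell$ homogeneous generators. So $N$ embeds in a sum of at most $\ell$ weight shifts of $Q_{n\ell}$. Let $N'$ be the same sum with $Q_{n\ell+\delta}$ in place of $Q_{n\ell}$.
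\end{proof}

\subsection{Morava modules}
Lemma~\ref{lem:period} says nothing about $E_0$ beyond order $p$. For this reason we treat the group and the Lubin--Tate parameters separately. Write $\Ext_{W,G}$ for $\Ext$ in the category of discrete $p$-power torsion $W$-modules with a semilinear action of $G$.

\begin{lem}\label{lem:group}
A $W$-$G$-module $N$ of length at most $\ell$ embeds in a $W$-$G$-module $N'$ of uniformly bounded length, so that $\Ext^s_{W,G}(L,N)\to\Ext^s_{W,G}(L,N')$ is zero for all $s>0$ and all simple $L$.
\end{lem}
\begin{proof}
Decomposing by weights and using Galois descent, embed $N$ in a semilinear $\Delta$-module $\widetilde N$ that is a sum of at most $\ell$ copies of $W[1/p]/W$. The module coinduced from $\Delta$ to $G$ is the union of its submodules $\Hom_{\Z_p}(\Lambda/\Fil^j,\widetilde N)$. The natural embedding of $N$ lands in the submodule with $j=n\ell$. Let $N'$ be the one with $j=n\ell+\delta$.

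As $\Lambda$-modules, these submodules are sums of copies of $Q_j$. Since $\Delta$ has order prime to $p$, the group $\Ext^s_{W,G}(L,-)$ is a natural direct summand of $\Ext^s_\Lambda(\F_p,-)$. Now apply Lemma~\ref{lem:filtered}.
\end{proof}

\begin{lem}\label{lem:AR}
Let $C=E_0/p^c$ and $a\ge c$. Then the map
\[
\Tor^{E_0}_*(\F_q,I^{a+n}C)\to\Tor^{E_0}_*(\F_q,I^aC)
\]
is zero.
\end{lem}
\begin{proof}
Write $E_0=W[[u_1,\dots,u_{n-1}]]$, and let $K$ be the Koszul complex on $p,u_1,\dots,u_{n-1}$. Filter $K\otimes C$ by the subcomplexes $K^{(m)}=\bigoplus_iK_i\otimes I^{m-i}C$. The associated graded is the Koszul complex of $\F_q[\varpi,u_1,\dots,u_{n-1}]/\varpi^c$, whose homology lies in filtration degrees $0$ and $c$. By completeness, $K^{(m)}$ is acyclic for $m>c$. The claim follows from the inclusions
\[
K\ot I^{a+n}C\subset K^{(a+n)}\subset K\otimes I^aC.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:efface}
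The categories $\cA_p\subset\cG_p$ satisfy the hypotheses of Proposition~\ref{prop:criterion}.
\end{prop}
\begin{proof}
Hypotheses (a) and (b) are (F1) and (F2). For (c), we may work with discrete $E_0$-$G$-modules by (F3). Let $N\in\cA_p$ have length at most $\ell$, and choose $N\hookrightarrow N'$ as in Lemma~\ref{lem:group}. Put
\[
N_a=\Hom_W(E_0/I^a,N'),\qquad N_\infty=\colim_aN_a .
\]
The functor $N'\mapsto N_\infty$ is right adjoint to forgetting the $E_0$-module structure. It is exact, because $E_0$ is topologically free over $W$. Hence
\[
\Ext^s(L,N_\infty)=\Ext^s_{W,G}(L,N').
\]
So the adjoint map $N\to N_\infty$ is zero on $\Ext^s(L,-)$ for $s>0$.

Let $a$ be the length of $N'$. The map $N\to N_\infty$ is injective and lands in $N_a$. It remains to show that the classes from $N$ already vanish in $N_{a'}$ for a uniformly bounded $a'$.

As a $W$-module, $N'$ is a sum of modules $W/p^c$ with $c\le a$. For $b\ge a$, the $E_0$-module $N_\infty/N_b$ is therefore a sum of Matlis duals of modules $I^b(E_0/p^c)$. By Lemma~\ref{lem:AR}, the map $N_\infty/N_b\to N_\infty/N_{b+n}$ is zero on $\Ext^*_{E_0}(L,-)$. The spectral sequence
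\[
H^i\big(G;\Ext^j_{E_0}(L,-)\big)\Longrightarrow\Ext^{i+j}(L,-)
\]
has at most $n+1$ nonzero rows. So, with $a'=a+n(n+1)$, the map $N_\infty/N_a\to N_\infty/N_{a'}$ is zero on $\Ext^*(L,-)$.

Now take a class in $\Ext^s(L,N)$ with $s>0$. Its image in $\Ext^s(L,N_a)$ vanishes in $N_\infty$, so it is the boundary of a class in $\Ext^{s-1}(L,N_\infty/N_a)$. By naturality of the boundary map, its image in $\Ext^s(L,N_{a'})$ is zero. The length of $N_{a'}$ is at most the product of the lengths of $E_0/I^{a'}$ and $N'$, and both are uniformly bounded.
\end{proof}

\subsection{The proof of the main result}

\begin{thm}\label{thm:main}
Let $\cF$ be a non-principal ultrafilter on the primes. There are equivalences of stable $\infty$-categories
\[
\Prodb\Sp_{n,p}\;\simeq\;\cD^b\big(\cH(k[[\varpi]],X_\cF)\big)/\Theta\;\simeq\;\Prodb\Per\big(\Ind\cH(\F_p[[\varpi]],\Z/(p^n-1))\big).
\]
The composite preserves length. Multiplication by $p$ on the left corresponds to multiplication by $\varpi$.
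\end{thm}
\begin{proof}
By \eqref{eq:alg} and Propositions~\ref{prop:efface} and~\ref{prop:criterion}, the left side is $\cD^b(\Prodb\cA_p)/\Theta$. By Corollary~\ref{cor:ff} and Proposition~\ref{prop:criterion}, the right side is
\[
\cD^b\big(\Prodb\cH(\F_p[[\varpi]],\Z/(p^n-1))\big)/\Theta .
\]
Corollary~\ref{cor:abelian} identifies both with the middle term, and it sends $p$ to $\varpi$. The simple objects correspond, so length is preserved by the last assertion of Proposition~\ref{prop:criterion}.
\end{proof}

\section{Applications}

We first record two formal consequences of Theorem~\ref{thm:main}. We then turn to homotopy groups, where the results of Section~\ref{sec:lin} give explicit bounds on the prime.

\subsection{The transfer principle}
Consider the first order language of triangulated categories, with predicates for having length at most $\ell$. Call a sentence \emph{bounded} if it satisfies two conditions. All of its variables range over objects of length at most some fixed $\ell$, and morphisms between them. Its truth is invariant under triangulated equivalences that preserve length.

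\begin{cor}\label{cor:transfer}
For all but finitely many primes $p$, a given bounded sentence holds in the homotopy category of $\Sp_{n,p}$ if and only if it holds in that of $\Per(\Ind\cH(\F_p[[\varpi]],\Z/(p^n-1)))$.
\end{cor}
\begin{proof}
Otherwise, choose a non-principal ultrafilter containing the set of primes at which the truth values differ. Homotopy categories commute with ultraproducts. By \L o\'s's theorem, the sentence would distinguish the two sides of Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}
The group of $k$-algebra automorphisms of $k[[\varpi]]$ acts on $\Prodb\Sp_{n,p}$ by exact autoequivalences. The automorphism $\varpi\mapsto\varphi(\varpi)$ carries multiplication by $p$ to multiplication by $\varphi(\varpi)$.
\end{cor}
\begin{proof}
An automorphism of $R=k[[\varpi]]$ acts on the coefficients of matrices and polynomials. It preserves $\fr$, $A$, $\fm$, $\cO(1)$, and the weights. Transport of structure gives an action on $\cH(R,X_\cF)$ that commutes with the twist.
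\end{proof}

\subsection{Homotopy groups}
Suppose that $2p-2>n^2+n$, and let $N\in\cA_p$ lie in the block of $E_0$. By Theorem~\ref{thm:PP}, there is a spectrum $Y(N)$ with $E_0Y(N)=N$ and $E_1Y(N)=0$. We write $S/I^\ell=Y(E_0/I^\ell)$.

The $E$-based Adams spectral sequence of $Y(N)$ has $E_2$-term $H^s(G;N\otimes\omega^t)$. This vanishes unless $p-1$ divides $t$ and $s\le n^2$. There is no room for differentials or extensions, so
\begin{equation}\label{eq:collapse}
\pi_jY(N)\cong\bigoplus_{2t-s=j}H^s(G;N\otimes\omega^t),
\end{equation}
with at most one nonzero summand.

\begin{thm}\label{thm:effective}
If $p\ge2n\ell+\delta$, then for every $j\in\Z$,
\[
\pi_j(S/I^\ell)\cong\bigoplus_{2t-s=j}H^s\big(\fr_{\Z_p};\cO(-t)/\fm^\ell\big)_0 ,
\]
where weights are taken modulo $q-1$. For each $t$, the complex computing the right side has at most $2^{n^2}$ cyclic summands.
\end{thm}
\begin{proof}
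The formula follows from \eqref{eq:collapse}, Lemma~\ref{lem:period}, and Theorem~\ref{thm:abelian}.

The module $\cO(-t)/\fm^\ell$ is the sum of the cyclic groups $\Z/p^{\ell-|\alpha|}\cdot w^\alpha e_0^{-t}$ over $|\alpha|<\ell$. The weight of $w^\alpha$ is $\sum_i\alpha_i(p^{n-i}-1)$, an integer in $[0,q-1)$. After division by $p-1$, its base $p$ digits are the partial sums of $\alpha$, because $|\alpha|<p$. So distinct monomials have distinct weights. Each of the $2^{n^2}$ basis cochains therefore pairs with at most one monomial in weight zero.
\end{proof}

We now let the prime vary. Let $N$ be a $\Z^n$-graded $B$-module over $\Z[\varpi]$. Assume that it is finitely generated over $\Z$, killed by a power of $J$, and that the coordinates of each of its weights add up to zero. Specializing $\varpi$ to $p$ gives an object $N\otimes_{\Z[\varpi]}\Z_p$ of $\cH(\Z_p,\Z/(q-1))$, whose length is uniformly bounded. For large $p$, Theorem~\ref{thm:abelian} turns it into a Morava module $N_p$ in the block of $E_0$. For example, $N=A/\fm^\ell$ gives $N_p=E_0/I^\ell$.

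\begin{thm}\label{thm:constant}
For every such $N$, every $f\in\Z[x]$, and every $j\in\Z$, there are positive integers $a_1,\dots,a_r$ such that
\[
\pi_{2f(p)+j}Y(N_p)\cong\Z/p^{a_1}\oplus\dots\oplus\Z/p^{a_r}
\]
for all sufficiently large $p$.
\end{thm}
\begin{proof}
By \eqref{eq:collapse}, it suffices to treat $H^s(G;N_p\otimes\omega^{g(p)})$ for a fixed $s$ and a fixed polynomial $g=\sum g_mx^m\in\Z[x]$. Put $\lambda=\sum g_m\varepsilon_{-m}\in\Z^n$. Its image in $\Z/(q-1)$ is $g(p)$.

The formulas for $\cO(t)$ make sense for any scalar $t$. Let $N_g$ be $N$ with the action twisted by the scalar $t=-g(\varpi)$ and with weights shifted by $-\lambda$. Let $C^\bullet$ be the part of $\Hom_{\Z[\varpi]}(\bigwedge^\bullet\fr,N_g)$ of weight $0\in\Z^n$.

Only finitely many weights occur in the full complex. A nonzero element of $\Z^n$ has nonzero image in $\Z/(q-1)$ for all large $p$. So, for large $p$, Theorem~\ref{thm:abelian} gives
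\[
H^s(G;N_p\otimes\omega^{g(p)})\cong H^s\big(C^\bullet\otimes_{\Z[\varpi]}\Z_p\big).
\]

The terms, cycles, boundaries, and cohomology groups of $C^\bullet$ are finitely generated over $\Z$ and killed by a power of $\varpi$. Rationally they are sums of modules $\Q[\varpi]/\varpi^a$. After inverting a single integer $m$, they become sums of modules $\Z[1/m][\varpi]/\varpi^a$.

If $p\nmid m$, the tensor product of such a module with $\Z_p$ over $\Z[\varpi]$ is $\Z/p^a$, and the higher $\Tor$ groups vanish. Hence cohomology commutes with this specialization. The exponents $a_i$ are those in the decomposition $H^s(C^\bullet)\otimes\Q\cong\bigoplus_i\Q[\varpi]/\varpi^{a_i}$.
\end{proof}

\subsection{The size of local homotopy groups}
The homotopy of $S/I$ has period $2(q-1)$. Put
\[
d(n,p)=\sum_{j=0}^{2(q-1)-1}\dim_{\F_p}\pi_j(S/I).
\]
Let $\Cl_2(\theta)=\sum_{m\ge1}\sin(m\theta)/m^2$ be the Clausen function, and put $c=\Cl_2(\pi/3)/2\pi$.

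\begin{thm}\label{thm:size}
For $p\ge2n+\delta$, with an implied constant independent of $p$,
\[
\exp\big(cn^2-O(n\log n)\big)\le d(n,p)\le2^{n^2}.
\]
A lower bound of the same form holds for $\dim_{\F_p}\pi_jL_{K(n)}(S/p)$, for some $j$ with $|j|\le2p^n+n^2$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:effective}, $d(n,p)$ is the total dimension of $H^*(\fr/p\fr;\F_p)$. The upper bound follows.

The Lie algebra $\fr/p\fr$ is also the reduction modulo $\varpi$ of $\fr$ over $\F_p[\varpi]$. So it is graded both by weight and by the power of $\varpi$. Its basis consists of the maps $e_a\mapsto e_b$ for $a<b$, and the maps $e_a\mapsto\varpi e_b$ for $b\le a$. The graded Euler characteristic of its homology is
\[
\chi(z,y)=\prod_{a<b}\Big(1-\frac{z_b}{z_a}\Big)\prod_{b\le a}\Big(1-y\,\frac{z_b}{z_a}\Big).
\]
Therefore $d(n,p)\ge|\chi(z,y)|$ whenever all the variables have absolute value one.

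Take $z_a=e^{-2\pi ia/n}$ and $y=e^{i\theta}$, where $\theta$ is an odd multiple of $\pi/n$ within $\pi/n$ of $\pi/3$. The first product has absolute value $n^{n/2}\ge1$. The logarithm of the absolute value of the second is
\[
\sum_{m=0}^{n-1}(n-m)\log\big|1-e^{i(\theta+2\pi m/n)}\big|
=n^2\int_0^1(1-x)\log\big|1-e^{i(\theta+2\pi x)}\big|\,dx+O(n\log n).
\]
The error estimate holds because the logarithm is monotone on each of at most three intervals, and the sample points stay at distance at least $1/2n$ from its singularity.

We have $\log|1-e^{i\phi}|=-\sum_{m\geq1}\cos(m\phi)/m$ in $L^2$, and
\[
\int_0^1(1-x)\cos(m\theta+2\pi mx)\,dx=-\frac{\sin(m\theta)}{2\pi m}.
\]
So the integral equals $\Cl_2(\theta)/2\pi=c+O(1/n)$. This proves the lower bound.

For the last claim, note that the cochains occupy at most $(2n-1)^n$ weights and $n^2+1$ cohomological degrees. So a single group $H^s(G;\omega^t/I)$, with $0\le t<q-1$, has dimension at least $\exp(cn^2-O(n\log n))$. Let $I_i=(p,v_1,\dots,v_{i-1})$. For $1\le i<n$ there are exact sequences
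\[
0\to\omega^{t-(p^i-1)}/I_i\xrightarrow{\,v_i\,}\omega^t/I_i\to\omega^t/I_{i+1}\to0 .
\]
They bound this dimension by the sum of the dimensions of $2^{n-1}$ groups $H^{s'}(G;\omega^{t'}/p)$, each with $|t'|<p^n$. The descent spectral sequence for $L_{K(n)}(S/p)$ collapses, for the same reason as in \eqref{eq:collapse}. So each of these groups that is nonzero equals $\pi_{2t'-s'}L_{K(n)}(S/p)$, and the claim follows.
\end{proof}

\end{document}
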